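\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\npath}{n_{\rm paths}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\op}{\mathtt{(}}
\newcommand{\cl}{\mathtt{)}}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\title{There is no infinite noodle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\slshape\bfseries Abstract.}
We prove that the union of two independent uniform infinite non-crossing perfect matchings of $\Z$ almost surely has only finite clusters, as conjectured by Curien, Kozma, Sidoravicius and Tournier. We also disprove their more general conjecture on independent totally ergodic matchings, with a counterexample in which the two matchings are non-crossing and have the same law.\par}

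\section{Introduction}

Let $\omega^+$ and $\omega^-$ be two independent sequences of i.i.d.\ uniform signs indexed by $\Z$. If we read $+1$ as an opening parenthesis and $-1$ as a closing one, each sequence almost surely encodes a non-crossing perfect matching of $\Z$. We draw the first matching with semicircles above the real line and the second with semicircles below it. Their union is a graph $G$ whose clusters are cycles or bi-infinite paths, and $\npath$ denotes the number of the latter. Curien, Kozma, Sidoravicius and Tournier \cite[Theorem 1]{CKST} proved that $\npath$ is either almost surely $0$ or almost surely $1$. They conjectured that the hypothetical infinite path, the \emph{infinite noodle}, does not exist. We confirm this.

\begin{theorem}\label{thm:main}
Almost surely, $\npath=0$.
\end{theorem}

The same authors conjectured a much more general statement: if two independent random matchings of $\Z$, planar or not, are stationary and ergodic under every non-zero translation, then almost surely their union does not have a unique infinite cluster. This turns out to be false, even under the additional assumptions of planarity and of symmetry between the two sides.

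\begin{theorem}\label{thm:counter}
There is a law on non-crossing perfect matchings of $\Z$, stationary and ergodic under every non-zero translation, such that the union of two independent samples almost surely has exactly one infinite cluster.
\end{theorem}

Any proof of Theorem~\ref{thm:main} must therefore use more about the uniform law than its ergodicity. We describe some earlier work before explaining what we use.

\medskip
\paragraph{\textsc{Meandric systems}.}
The finite version of the model, a pair of independent uniform non-crossing matchings of $2n$ points, is the uniform meandric system. F\'eray and Th\'evenin \cite{FT} showed that it converges locally to $G$ and deduced a law of large numbers for its number of cycles. Borga, Gwynne and Park \cite{BGP} gave a polynomial lower bound on the size of its largest cycle, and conjectured that this size is $n^{\alpha+o(1)}$ with $\alpha=(3-\sqrt2)/2$. They also proved that a half-plane variant of $G$ has no infinite path. That is the closest earlier result to Theorem~\ref{thm:main}; the question for $G$ itself is recorded as open in both papers. Theorem~\ref{thm:main} has the following consequences.

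\begin{corollary}
Almost surely, every point of $\R\setminus\Z$ is surrounded by infinitely many cycles of $G$. The size of the largest cycle of a uniform meandric system on $2n$ points, divided by $n$, tends to $0$ in probability.
\end{corollary}

\paragraph{\textsc{Percolation}.}
As explained in \cite{BGP}, the clusters of $G$ are the interfaces of a black and white percolation on a random planar map. An infinite noodle would mean that both colours percolate. The classical arguments against such coexistence, due to Harris \cite{Harris}, Zhang (see \cite[Section 11.3]{Grimmett}) and Sheffield \cite{Sheffield}, rely on positive association. No such property is known here, and the simulations of Wei \cite{Wei} suggest that natural crossing events are negatively correlated. Glazman, Harel and Zelesko \cite{GHZ} overcame a similar obstacle in the loop $O(n)$ model by conditioning on an environment given which positive association holds. We also condition on an environment. In our case, however, the conditioning destroys the symmetry between the colours, and most of the work goes into recovering it.

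\medskip
\paragraph{\textsc{Proof sketch}.}
Suppose that the noodle exists. Orient it with black on its left, and let $\chi$ be the cyclic order in which it visits three distant places. Translating the whole configuration by one step exchanges the colours, so it reverses $\chi$. We show that translating only $\omega^+$, or only $\omega^-$, preserves $\chi$ with high probability. This is a contradiction.

There are two ingredients. The first, in \S\ref{sec:finite}, is an inequality valid for all functions: the effect of translating $\omega^+$ is at most a constant times the total squared effect of rewiring two adjacent upper arcs. Its proof starts from the factorisation of the Kreweras complement into toggles, due to Einstein, Farber, Gunawan, Joseph, Macauley, Propp and Rubinstein-Salzedo \cite[Proposition 3.3 and Theorem 5.2]{toggles}. The second, in \S\ref{sec:tripods}, is that $\chi$ is close both to an increasing function and to a decreasing one. This makes it insensitive to swaps of neighbouring lower parentheses, and after inserting six sites such a swap can imitate any rewiring of the upper arcs. We combine the two in \S\ref{sec:notone}. Theorem~\ref{thm:counter} is proved independently in \S\ref{sec:counter}.

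\medskip
\noindent Our argument uses the uniqueness theorem of \cite{CKST} and is not quantitative. In particular we do not obtain the polynomial tail for the size of the cluster of $0$ that is predicted in \cite{BGP}.

\section{Finite configurations}\label{sec:finite}

We write an arc as $(a,b)$ with $a<b$. In a non-crossing perfect matching, $a$ and $b$ have opposite parities. The \emph{parent} of an arc is the smallest arc of the same matching that encloses it. To \emph{lower} an arc $(a,b)$ with parent $(c,d)$ is to replace these two arcs by $(c,a)$ and $(b,d)$. Two non-crossing matchings are \emph{neighbours} if they differ in exactly two arcs. One of them is then obtained from the other by a unique lowering.

Let $\mathcal M_n$ be the set of non-crossing perfect matchings of $\{1,\dots,2n\}$, and let $\rho$ act on it by the rotation $x\mapsto x+1 \pmod{2n}$. For $g:\mathcal M_n\to\R$, put
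\[
D(g)=\sum_{\{M,M'\}\text{ neighbours}}\big(g(M)-g(M')\big)^2 .
\]
The rotation changes of order $n$ arcs, so the point of the next lemma is that the constant does not depend on $n$.

\begin{lemma}\label{lem:rotation}
For every $n$ and every $g:\mathcal M_n\to\R$,
\[
\sum_{M\in\mathcal M_n}\big(g(M)-g(\rho M)\big)^2\le 7D(g).
\]
\end{lemma}

\begin{proof}
Call an arc even or odd according to the parity of its left end, and let $\ev(M)$ be the set of even arcs of $M$. Let $A$ be the set of pairs $(a,b)$ with $1<a<b<2n$, $a$ even and $b$ odd, ordered lexicographically. Let $\mathcal F$ be the family of subsets of $A$ made of non-crossing arcs with distinct ends. Then $\ev$ is a bijection from $\mathcal M_n$ to $\mathcal F$. Indeed, given $F\in\mathcal F$, the unused sites lying directly under a given arc of $F$, or under none, alternate in parity, starting with an odd one and ending with an even one. The only way to join them by non-crossing odd arcs is to pair consecutive ones. An even arc always has a parent, which is odd, so removing an arc from $\ev(M)$ amounts to lowering it.

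For $t=(a,b)\in A$ write $t-1=(a-1,b-1)$, and note that $t\in\rho M$ if and only if $t-1\in M$. We pass from $\ev(M)$ to $\ev(\rho M)$ one element of $A$ at a time, by setting
\begin{align*}
\Phi_t(M)&=\{s\in A: s<t,\ s-1\in M\}\cup\{s\in A: s\ge t,\ s\in M\},\\
\Phi'_t(M)&=\{s\in A: s\le t,\ s-1\in M\}\cup\{s\in A: s>t,\ s\in M\}.
\end{align*}
The first $\Phi_t$ is $\ev$, the last $\Phi'_t$ is $\ev\circ\rho$, and $\Phi'_t=\Phi_{t'}$ if $t'$ is the successor of $t$.

Fix $t=(a,b)\in A$. To each $M$ containing $t$ we associate, in two steps, a matching $M'$ containing $t-1$. If $b=a+1$, let $M_1=M$. Otherwise let $q$ be the partner of $b-1$, and obtain $M_1$ by lowering $(q,b-1)$, whose parent is $t$. In both cases $M_1$ contains $(b-1,b)$ and matches the sites of $[a,b-2]$ among themselves. Let $p\notin[a-1,b]$ be the partner of $a-1$. In $M_1$, replace the arcs $(b-1,b)$ and $\{a-1,p\}$ by $(a-1,b-1)$ and $\{p,b\}$. This creates no crossing and defines $M'$.

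The map $M\mapsto M'$ is injective, since both steps can be undone. It is therefore a bijection from $\{M:t\in M\}$ to $\{M':t-1\in M'\}$, because $\rho$ shows that these two sets have the same size. The two sets are also disjoint. Apart from $t$ and $t-1$, the matchings $M$ and $M'$ differ only in the following arcs:
\begin{itemize}
\item if $b>a+1$, the odd arc $(q,b-1)$ and the even arc $(a,q)$;
\item if $p<a-1$, the even arcs $(p,a-1)$ and $(p,b)$;
\item if $p>b$, the odd arcs $(a-1,p)$ and $(b,p)$.
\end{itemize}
The even arcs in this list come before $t$, and the odd ones come after $t-1$, in lexicographic order. So none of them is seen by $\Phi_t$ or $\Phi'_t$, and
\[
\Phi'_t(M')=\Phi_t(M),\qquad \Phi'_t(M)=\Phi_t(M')=\Phi_t(M)\setminus\{t\}.
\]
On matchings containing neither $t$ nor $t-1$, the maps $\Phi_t$ and $\Phi'_t$ agree. Thus $\Phi'_t$ is the composition of $\Phi_t$ with an involution of $\mathcal M_n$. By induction, every $\Phi_t$ is a bijection from $\mathcal M_n$ to $\mathcal F$.

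Let $\tilde g=g\circ\ev^{-1}$. Telescoping over $t$ and grouping $M$ with $M'$, we get
\begin{multline*}
\sum_M g(M)\big(g(M)-g(\rho M)\big)
=\sum_{t\in A}\sum_M g(M)\big(\tilde g(\Phi_t(M))-\tilde g(\Phi'_t(M))\big)\\
=\sum_{t\in A}\sum_{M\ni t}\big(g(M)-g(M')\big)\big(\tilde g(\Phi_t(M))-\tilde g(\Phi_t(M)\setminus\{t\})\big).
\end{multline*}
Since $\Phi_t$ is a bijection, each lowering of an even arc appears exactly once in the second factor. The squares of the second factors thus sum to at most $D(g)$. For the first factor we use
\[
\big(g(M)-g(M')\big)^2\le2\big(g(M)-g(M_1)\big)^2+2\big(g(M_1)-g(M')\big)^2 .
\]
A pair of neighbours arises as $\{M,M_1\}$ for at most one $(M,t)$. It arises as $\{M_1,M'\}$ for at most four, since it suffices to say which matching is $M'$ and which of its two distinguished arcs is $t-1$. So the squares of the first factors sum to at most $10D(g)$. By Cauchy--Schwarz,
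\[
\sum_M\big(g(M)-g(\rho M)\big)^2=2\sum_M g(M)\big(g(M)-g(\rho M)\big)\le2\sqrt{10}\,D(g).\qedhere
\]
\end{proof}

We now return to the infinite model, and write $\omega=(\omega^+,\omega^-)$ and $\|\cdot\|$ for the norm of $L^2(\prob)$. Let $T^+$ move $\omega^+$ one step to the right and leave $\omega^-$ unchanged. Define $T^-$ similarly, and let $T=T^+T^-$. Almost surely every arc has a parent. If $\omega_a^+=+1$, let $L_a\omega$ be obtained by lowering the upper arc that opens at $a$; otherwise let $L_a\omega=\omega$.

\begin{lemma}\label{lem:shift}
For every bounded measurable function $g$ of $\omega$,
\[
\|g-g\circ T^+\|^2\le7\sum_{a\in\Z}\|g-g\circ L_a\|^2 .
\]
\end{lemma}

\begin{proof}
Let $J_N$ be the largest upper arc which is contained in $[-N,N]$ and passes over $1/2$. Let $\rho_N$ rotate the upper matching on the sites strictly inside $J_N$, and do nothing if there is no such arc. Given $J_N$, the other upper letters and $\omega^-$, the matching of these sites is uniform. Hence $\rho_N$ preserves $\prob$, and Lemma~\ref{lem:rotation}, applied conditionally, gives the inequality with $\rho_N$ in place of $T^+$.

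As $N\to\infty$, the ends of $J_N$ tend to $\pm\infty$. So for each $x$, the upper letter of $\rho_N\omega$ at $x$ is eventually $\omega^+_{x-1}$. It follows that $g\circ\rho_N\to g\circ T^+$ in $L^2$ when $g$ depends on finitely many letters. This extends to all $g$ by density, since all these maps preserve $\prob$.
\end{proof}

\section{Tripods}\label{sec:tripods}

Call the interval $(x,x+1)$ \emph{gap $x$}. A \emph{region} is a connected component of the complement of the arcs in the plane. A \emph{face} is a component of this complement in the open upper or lower half-plane, and we say that a face contains the gaps on its boundary. All the gaps of a region have the same parity. We colour the region black if they are even and white if they are odd. Each arc then has one black side and one white side.

Fix an integer $R\ge1$. For even $x$, the \emph{hole} $H_x$ is a vertical segment which starts at the middle of gap $x$, goes down across exactly $R$ lower arcs, and ends inside a face. Let $\bx=(x_1,x_2,x_3)$ be an increasing triple of even integers.

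\begin{definition}
A \textbf{tripod} consists of three simple polygonal curves with a common starting point and otherwise disjoint, such that the $i$-th curve ends on $H_{x_i}$ and has no other point on the three holes. It is \emph{positive} if the curves leave their starting point in the counterclockwise order $1,2,3$, and \emph{negative} otherwise. It is black, or white, if it lies in a region of that colour.
\end{definition}

A black tripod and a white tripod always have opposite signs. Indeed, once each hole is contracted to a point they form three disjoint paths between two vertices, and in the plane such paths leave the two vertices in opposite cyclic orders. We put
\begin{align*}
f_\bx&=\mathbf 1\{\text{there is a positive black tripod}\},\\
h_\bx&=\mathbf 1\{\text{there is a negative white tripod}\},
\end{align*}
and $\varepsilon_\bx=\prob(f_\bx\ne h_\bx)$. These functions are measurable, since the existence of a tripod is witnessed by finitely many letters. They depend only on the picture formed by the arcs, the colours and the holes, up to orientation-preserving homeomorphisms of the plane. In particular the arcs need not be drawn as semicircles, as long as each lower arc meets each vertical line at most once.

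The aim of this section is to show that $f_\bx$ is almost invariant under $T^+$ when it almost coincides with $h_\bx$. Group the sites into \emph{pairs} $\{2k-1,2k\}$, and let $s_k$ swap the two lower letters of the $k$-th pair. For a bounded function $\varphi$, let $S\varphi(\omega)$ be the mean of $\varphi$ after each $s_k$ has been applied to $\omega$ independently with probability $1/2$. Then $S$ is the conditional expectation given the \emph{environment}, which consists of $\omega^+$ and of the sums $\omega^-_{2k-1}+\omega^-_{2k}$.

\begin{lemma}\label{lem:harris}
We have
\[
\|f_\bx-Sf_\bx\|^2\le\varepsilon_\bx
\qquad\text{and}\qquad
\sum_{k\in\Z}\big\|S|f_\bx-f_\bx\circ s_k|\big\|^2\le4\varepsilon_\bx .
\]
\end{lemma}

\begin{proof}
We drop the index $\bx$ and put $\eta_k=(\omega^-_{2k-1}-\omega^-_{2k})/2$. The environment determines which $\eta_k$ vanish, and given the environment the others are independent uniform signs.

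Changing $\eta_k$ from $-1$ to $+1$ replaces two lower arcs $(l,2k-1)$ and $(2k,r)$ by $(l,r)$ and $(2k-1,2k)$. In the picture, this amounts to painting black a thin band just below the white gap $2k-1$. The holes are not affected, since they start from even gaps. Hence $f$ is increasing and $h$ is decreasing in each non-zero $\eta_k$.

By Harris' inequality \cite{Harris}, an increasing and a decreasing function of independent signs have non-positive covariance. Given the environment, we thus have $\operatorname{Var}(f)\le\operatorname{Var}(f-h)\le S\big((f-h)^2\big)$. Taking expectations gives the first bound. Monotonicity also gives
\[
0\le S|f-f\circ s_k|=2S(\eta_kf)\le2S\big(\eta_k(f-h)\big).
\]
By Bessel's inequality, the squares of the right-hand sides sum to at most $4S\big((f-h)^2\big)$. This gives the second bound.
\end{proof}

Lemma~\ref{lem:harris} controls swaps below the line, whereas Lemma~\ref{lem:shift} asks about lowerings above it, which may involve arbitrarily long arcs. The next lemma converts one into the other at a bounded cost. Let $\mathcal Y(\bx)$ be the set of the four triples obtained by adding $6$ to the last $0$, $1$, $2$ or $3$ coordinates of $\bx$.

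\begin{lemma}\label{lem:insertion}
We have
\[
\sum_{a\in\Z}\|Sf_\bx-(Sf_\bx)\circ L_a\|^2\le2^{23}\sum_{\by\in\mathcal Y(\bx)}\varepsilon_\by .
\]
\end{lemma}

\begin{proof}
Fix $a$. Let $\iota\omega$ be obtained by inserting six new sites $1',\dots,6'$ immediately after $a$, with
\[
\text{upper letters }\ \op\,\cl\,\cl\,\cl\,\op\,\op
\qquad\text{and lower letters }\ \op\,\op\,\cl\,\op\,\cl\,\cl .
\]
Everything to the right of $a$, holes included, is moved by $6$. The new triple $\by\in\mathcal Y(\bx)$ depends only on $a$ and $\bx$.

Suppose that $\omega^+_a=+1$, and let $(a,b)$ be the upper arc at $a$ and $(c,d)$ its parent. Keeping the old names for the old sites, $\iota$ replaces these two arcs by $(1',2')$, $(a,3')$, $(c,4')$, $(5',d)$ and $(6',b)$. The lower letters match the new sites among themselves, as follows (see Figure~\ref{fig:gadget}).
\[
\begin{array}{l|l|l}
\text{lower letters}&\text{new lower arcs}&\text{resulting connections}\\ \hline
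\text{as inserted}&(1',6'),\ (2',3'),\ (4',5')&a\text{ to }b,\ c\text{ to }d\\
3'\text{ and }4'\text{ swapped}&(1',6'),\ (2',5'),\ (3',4')&c\text{ to }a,\ b\text{ to }d\\
4'\text{ and }5'\text{ swapped}&(1',4'),\ (2',3'),\ (5',6')&c\text{ to }a,\ b\text{ to }d
\end{array}
\]
No cycle is formed on the new sites. The real line plays no role in the definition of a tripod, so we may redraw it to pass below the three new lower arcs, away from the holes. We then see the picture of $\omega$ in the first case, and that of $L_a\omega$ in the other two. One of $\{3',4'\}$ and $\{4',5'\}$ is a pair, namely the one with index $k=\lceil a/2\rceil+2$. Therefore
\[
|f_\bx(\omega)-f_\bx(L_a\omega)|=\varphi(\iota\omega),\qquad\text{where }\varphi=|f_\by-f_\by\circ s_k| .
\]

\begin{figure}
\begin{tikzpicture}[scale=0.44]
\foreach \o in {0,11,22}{
  \begin{scope}[shift={(\o,0)}]
  \draw[gray] (-0.4,0)--(9.4,0);
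  \foreach \l/\r in {2/3,1/4,0/5,6/9,7/8}{\draw[thick] (\l,0) arc (180:0:{(\r-\l)/2});}
  \foreach \x in {2,...,7}{\fill (\x,0) circle (0.13);}
  \foreach \x/\n in {0/c,1/a,8/b,9/d}{\node at (\x,-0.6) {\small$\n$};}
  \end{scope}}
\foreach \l/\r in {2/7,3/4,5/6,13/18,14/17,15/16,24/27,25/26,28/29}{\draw[thick] (\l,0) arc (180:360:{(\r-\l)/2});}
\end{tikzpicture}
\caption{The six inserted sites (left), and the effect of swapping the lower letters at $3',4'$ (middle) or at $4',5'$ (right).}
\label{fig:gadget}
\end{figure}

We now average over swaps, which commute with $L_a$. Let $j$ be the index of the pair containing $a$. Its two sites and the six new ones make up four pairs of $\iota\omega$. The remaining pairs of $\iota\omega$ correspond to the remaining pairs of $\omega$. Since $\varphi\ge0$, its mean over swaps of the remaining pairs only is at most $2^4S\varphi$. Distinguishing whether $s_j$ is applied or not, we obtain
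\[
|Sf_\bx(\omega)-Sf_\bx(L_a\omega)|\le8\big(S\varphi(\iota\omega)+S\varphi(\iota s_j\omega)\big).
\]
This also holds, trivially, when $\omega^+_a=-1$. The law of $\iota\omega$ is $\prob$ conditioned on twelve letters, so its density is at most $2^{12}$. The same is true of $\iota s_j\omega$. Hence
\[
\|Sf_\bx-(Sf_\bx)\circ L_a\|^2\le2^{20}\big\|S|f_\by-f_\by\circ s_k|\big\|^2 .
\]
Each $k$ comes from two values of $a$, so summing over $a$ and applying Lemma~\ref{lem:harris} to each $\by$ concludes the proof.
\end{proof}

Since $T^+$ preserves $\prob$, we have
\[
\|f_\bx-f_\bx\circ T^+\|\le2\|f_\bx-Sf_\bx\|+\|Sf_\bx-(Sf_\bx)\circ T^+\|.
\]
Lemmas~\ref{lem:shift}, \ref{lem:harris} and~\ref{lem:insertion} now give an absolute constant $C$ such that, for all $R$ and $\bx$,
\begin{equation}\label{eq:key}
\prob\big(f_\bx\ne f_\bx\circ T^+\big)\le C\sum_{\by\in\mathcal Y(\bx)}\varepsilon_\by .
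\end{equation}

\section{\texorpdfstring{$\npath\ne1$}{The number of paths is not 1}}\label{sec:notone}

By \cite[Theorem 1]{CKST}, Theorem~\ref{thm:main} will follow if we rule out that $\npath=1$ almost surely. Assume that this is the case, and let $\Gamma$ be the infinite path. We orient every cluster so that black lies on its left. The path $\Gamma(T\omega)$ is then the translate of $\Gamma(\omega)$ with the opposite orientation. Exchanging $\omega^+$ and $\omega^-$ also reverses the order in which $\Gamma$ visits its sites.

We first check that $\Gamma$ is likely to cross a long hole, by the parity argument of \cite[Lemma 6.9]{BGP}.

\begin{lemma}\label{lem:exposed}
Almost surely, every gap has a lower arc of $\Gamma$ passing under it. Consequently $\delta_R=\prob(\Gamma\cap H_0=\emptyset)$ tends to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Call a gap exposed if there is no such arc. The sites of $\Gamma$ between two exposed gaps are matched among themselves by lower arcs, so their number is even. Hence all exposed gaps lie on the same side of $\Gamma$. Let $\sigma$ be $+1$ if this is the left side, $-1$ if it is the right side, and $0$ if no gap is exposed. Then $\sigma\circ T=-\sigma$. As $T^2$ is ergodic, $\sigma$ is almost surely constant, and so it is $0$.
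\end{proof}

By stationarity, the set of sites of $\Gamma$ is unbounded in both directions. Let $\gamma(x)$ be its smallest element that is at least $x$. For an increasing triple $\bx$ of integers, let $\chi_\bx=0$ if $\gamma(x_1),\gamma(x_2),\gamma(x_3)$ are not distinct. Otherwise let $\chi_\bx=+1$ if $\Gamma$ visits them in this order up to a cyclic permutation, and $\chi_\bx=-1$ if not. Note that $\chi_\bx$ does not depend on $R$.

For even $x$, consider the smallest subpath of $\Gamma$ containing $\gamma(x-1)$, $\gamma(x)$ and all arcs of $\Gamma$ that cross $H_x$. Let $K_x$ be the union of this subpath and of the cycles that cross $H_x$. We say that an even triple $\bx$ is \emph{good} if $\Gamma$ crosses its three holes and $K_{x_1},K_{x_2},K_{x_3}$ are disjoint. The set $K_x$ is finite, and the law of $K_x-x$ does not depend on $x$. Hence, for fixed $R$,
\begin{equation}\label{eq:good}
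\prob(\bx\text{ is not good})\le3\delta_R+o(1)\qquad\text{as }x_2-x_1,\ x_3-x_2\to\infty .
\end{equation}

\begin{lemma}\label{lem:good}
If $\bx$ is good, then $f_\bx=h_\bx=\mathbf 1\{\chi_\bx=+1\}$.
\end{lemma}

\begin{proof}
The path $\Gamma$ makes all its crossings of one hole $H'$, then all its crossings of a second hole $H$, then all its crossings of the third hole $H''$. Cut all clusters into \emph{strands} at their crossings with the holes. One strand $\beta$ goes from $H'$ to $H$, one strand $\beta'$ goes from $H$ to $H''$, and every other strand with an end on $H$ has both ends on $H$.

Start by following $\beta$. On each arrival at $H$, turn left and walk along $H$, going round its tip if necessary, until the next strand is met. This piece of $H$ is black, so that strand is oriented away from $H$, and we follow it. Distinct arrivals lead to distinct departures, so no strand is used twice and the walk eventually follows $\beta'$.

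Pushing the walk slightly to its left gives a simple black curve from $H'$ to $H''$ which, for a while, runs along $H$ with $H$ on its right. Add a short segment from the curve to $H$. We obtain a black tripod whose curves lead, in counterclockwise order, to $H'$, $H$ and $H''$. Its sign is $\chi_\bx$. The same construction with left and right exchanged gives a white tripod of sign $-\chi_\bx$. Since tripods of different colours have opposite signs, there is no black tripod of sign $-\chi_\bx$ and no white tripod of sign $\chi_\bx$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be even, $\bx=(0,n,2n)$ and $\chi_n=\chi_\bx$. By Lemma~\ref{lem:good} and \eqref{eq:good}, we have $\varepsilon_\by\le3\delta_R+o(1)$ for each $\by\in\mathcal Y(\bx)$. With \eqref{eq:key}, this gives
\[
\limsup_{n\to\infty}\prob(\chi_n\ne\chi_n\circ T^+)\le(12C+6)\,\delta_R .
\]
The left-hand side does not depend on $R$, so it vanishes by Lemma~\ref{lem:exposed}. Exchanging $\omega^+$ and $\omega^-$ preserves $\prob$, changes $\chi_n$ into $-\chi_n$ and conjugates $T^+$ to $T^-$. So the same conclusion holds for $T^-$, and therefore
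\[
\prob(\chi_n\ne\chi_n\circ T)\longrightarrow0 .
\]
On the other hand, $\chi_n\circ T=-\chi_{(-1,n-1,2n-1)}$. If $\bx$ is good, then $\gamma(x_i-1)$ and $\gamma(x_i)$ lie in the same one of three disjoint subpaths of $\Gamma$, and so $\chi_n\circ T=-\chi_n\ne0$. By \eqref{eq:good}, this has probability at least $1/2$ when $R$ and then $n$ are large. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of the corollary]
Let $N(x)$ be the number of cycles surrounding gap $x$. The cycle through $x+1$ is the only one that separates gaps $x$ and $x+1$. So if one $N(x)$ is finite then all of them are, and $\sigma=(-1)^{N(x)-x}$ does not depend on $x$. Put $\sigma=0$ if they are infinite. Then $\sigma\circ T=-\sigma$, and $\sigma=0$ almost surely as in Lemma~\ref{lem:exposed}.

By \cite[Proposition 5]{FT}, the empirical frequency of any finite pattern of letters in a uniform meandric system converges in probability to its probability under $\prob$. Hence the proportion of sites whose cycle stays within distance $r$ of them converges to the probability that the cluster of $0$ in $G$ is contained in $[-r,r]$. By Theorem~\ref{thm:main}, this tends to $1$ as $r\to\infty$. The second claim follows.
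\end{proof}

\section{A totally ergodic noodle}\label{sec:counter}

We now prove Theorem~\ref{thm:counter}. The law is built by cutting and stacking, the standard way of producing rank-one systems in ergodic theory. We arrange that both colours percolate, in the spirit of the hierarchical examples of H\"aggstr\"om and Mester \cite{HM}. Gaps, faces, regions and colours are as in \S\ref{sec:tripods}.

\medskip
\paragraph{\textsc{The law}.}
For even $r$, the \emph{comb} $C_r$ is the word $\op\cl\op\cl\cdots\op\cl$ with $r$ letters. A comb \emph{lies in} the face just outside its arcs, and this face contains every gap of its own colour along the comb. We define balanced words $w_m$ and $u_m$ for $m\ge3$, starting from $w_3=\op\cl$. Given $w_m$, put $\ell=|w_m|$ and $r=4\ell$, and let
\begin{align}
u_m&=C_r\ \op\ C_{r-2}\ w_m^{\,p}\ \cl\,, & N&=|u_m|=(p+8)\ell,\label{eq:u}\\
w_{m+1}&=u_m^{(m-1)q}\ C_r\ \op\ u_m^{\,q}\ C_c\ \cl\,, & c&=3mN-r-2,\label{eq:w}
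\end{align}
so that $|w_{m+1}|=m(q+3)N$. The integers $p=p_m$ and $q=q_m$ are at least $2^m$ and will be chosen in Lemma~\ref{lem:principal}. Step \eqref{eq:u} serves to build connections, and step \eqref{eq:w} to destroy periodicity.

Rename the sequence $w_3,u_3,w_4,u_4,\dots$ as $v_1,v_2,\dots$ The displayed copies of $v_j$ cover all of $v_{j+1}$ except a proportion which is summable in $j$. By Kolmogorov's extension theorem, we can choose a uniform position $U_j$ in each $v_j$ so that, whenever $U_{j+1}$ falls in a displayed copy of $v_j$, its position in that copy is $U_j$. Repeat $v_j$ periodically, with position $U_j$ at the origin. By the Borel--Cantelli lemma the copies containing the origin are eventually nested, and they exhaust $\Z$ because $U_j$ is uniform. The periodic words thus converge almost surely to a stationary bi-infinite word in which every parenthesis is matched. The corresponding matching has the law we want.

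\begin{lemma}\label{lem:ergodic}
This law is ergodic under translation by $k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Fix $i$, and choose uniformly one of the copies of $v_i$ obtained in $v_j$ by iterating the construction. Its starting position is a sum of independent offsets, one for each step. For large $m$, the integer $k$ divides $|w_m|$, hence also $r$ and $N$. Modulo $k$, the offset of step \eqref{eq:w} is then $1$ with probability $1/m$ and $0$ otherwise. Since $\sum1/m=\infty$, the starting position becomes uniform modulo $k$ as $j\to\infty$.

For large $i$, these copies cover all but a small proportion of $v_j$. It follows that the frequency in $v_j$ of any given finite pattern, along any residue class modulo $k$, converges to the probability of that pattern. Finally, for large $j$ the limiting word is covered by copies of $v_j$ outside a set of small expected density. So the ergodic averages of the pattern along $k\Z$ converge to a constant.
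\end{proof}

\paragraph{\textsc{Periodic pictures}.}
Perform the construction independently above and below the line. We call the two periodic words at stage $v_j$ the \emph{$v_j$-picture}. Each side of it has one unbounded face, the \emph{outer face}. An upper and a lower face are \emph{linked} if they contain a common gap, in which case they belong to the same region.

In a copy of $u_m$, the first $2r-1$ letters form the \emph{head} and $w_m^{\,p}$ is the \emph{body}. The face just outside the displayed parentheses of \eqref{eq:u} is the \emph{ground face} of the copy, and the face just inside them is its \emph{inner face}. The first comb of the head lies in the ground face and the second comb in the inner face. Along the body, the inner face contains a gap every $\ell$ steps. So if a comb of length at least $3\ell$ is opposite a body, the face in which it lies is linked to the inner face of that body whenever the two have the same colour.

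We call the $u_m$-picture \emph{generic} if the starting points of the upper copies are at distance at least $10r$ from those of the lower copies. This has probability at least $1-20r/N$. Each head is then opposite a body, and there are two cases.
\begin{itemize}
\item If the two ground faces have different colours, the first combs link every inner face to the ground face of the other side.
\item If they have the same colour, the second combs link the inner faces, alternately upper and lower, into a chain of the other colour. We call this chain the \emph{corridor}.
\end{itemize}

\begin{definition}
A gap of a generic $u_m$-picture is \textbf{principal} if its region contains an outer face or an inner face. A gap of a $w_m$-picture is \textbf{principal} if its region contains an outer face, or if the two outer faces have the same colour and its region is unbounded and of the other colour.
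\end{definition}

In all cases, the region of a principal gap is unbounded.

\begin{lemma}\label{lem:principal}
If $p_m$ and then $q_m$ are chosen large enough, the following holds with probability at least $1-5/m^2$. The $u_m$-picture is generic; every principal gap of the $w_m$-picture in $[-\ell,\ell]$ is principal in the $u_m$-picture; and every principal gap of the $u_m$-picture in $[-N,N]$ is principal in the $w_{m+1}$-picture.
\end{lemma}

\begin{proof}
\emph{From $w_m$ to $u_m$.} Up to translation there are finitely many $w_m$-pictures. In each of them, an unbounded region without an outer face contains two gaps congruent modulo $\ell$, so it is invariant under a non-zero translation. Hence there is a constant $B$, depending only on $w_m$, such that every principal gap $x$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $x$ is joined to an outer face, within its region, using only gaps at distance at most $B$;
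\item[(ii)] the colour of $x$ differs from that of both outer faces, and some curve in its region goes from $x$ to $+\infty$ using no gap to the left of $x-B$.
\end{enumerate}
With probability tending to $1$ as $p\to\infty$, the $u_m$-picture is generic and the interval $[-B-3\ell,B+3\ell]$ lies in a body on both sides. Along these two bodies the $u_m$-picture agrees with the $w_m$-picture, the inner faces playing the role of the outer faces.

Let $x\in[-\ell,\ell]$ be principal. In case (i), it is joined to an inner face. In case (ii), say that the lower body is the first to end on the right, and let $z$ be its last gap. In the $w_m$-picture $z$ belongs to the lower outer face, so the curve can only get past $z$ through a bounded upper face. Its first gap $y$ beyond $z$ therefore satisfies $y\le z+\ell$. The upper body extends past this upper face, so $x$ and $y$ are still joined in the $u_m$-picture. Now $y$ is on the first comb of the next lower copy, and its colour differs from that of $z$. So it belongs to the lower outer face.

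\smallskip
\emph{From $u_m$ to $w_{m+1}$.} In a copy of $w_{m+1}$, call $\op\,u_m^{\,q}\,C_c\,\cl$ the \emph{run}, and the face just inside its two parentheses the \emph{run face}. Call the subwords $C_r\,\op$ and $C_c\,\cl$ displayed in \eqref{eq:w} the \emph{opening} and the \emph{closing}. With probability tending to $1$ as $q\to\infty$, the openings and closings of the two sides are as far as we wish from each other and from the origin. They cut the line into \emph{stretches}.

Each stretch is a piece of a $u_m$-picture whose ground faces are outer faces or run faces. Relative to the start of $w_{m+1}$, the copies of $u_m$ start at $0$ modulo $N$ outside the run and at $r+1$ modulo $N$ inside it. So if the $u_m$-picture at the origin is generic, then in every stretch upper and lower copies start at distance at least $7r$ from each other. This is enough for the links described above. There are also the following links between stretches, which we state for the upper side.
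\begin{enumerate}
\item[(a)] A corridor just before an opening is linked to the run face. A corridor just after an opening is linked to the upper outer face.
\item[(b)] At a closing, the run face is linked to the lower ground face if they have the same colour. Otherwise there is a corridor just after the closing, and the run face is linked to it.
\end{enumerate}
For (a), note that the comb of the opening and the head that follows it are opposite a single lower body. The inner face of that body belongs to the corridor, on whichever side the corridor is. If the corridor comes before the opening, it has the colour of the run face, and the first comb of that head gives the link. If it comes after, it has the colour of the upper outer face, and the comb of the opening gives the link. For (b), the comb $C_c$ lies in the run face and is opposite an entire lower copy of $u_m$, which settles the first case. In the second case, the lower body opposite the next upper head is also opposite the last $3\ell$ letters of $C_c$, and its inner face belongs to the corridor.

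As $q\to\infty$, the proportion of the line covered by the runs of one side tends to $1/m$. We discard the event that upper and lower runs overlap and that the origin lies in some run. Its probability is at most $4/m^2+o(1)$. A principal gap of the $u_m$-picture is joined to an outer or an inner face within a distance that does not depend on $q$. It thus remains to show that, in the stretch of the origin, the ground faces and the inner faces near the origin belong to regions of principal gaps.

Suppose first that the two outer faces have different colours. If the origin is in no run, the inner faces are linked to the outer faces. Otherwise it is in, say, an upper run that meets no lower run. The run face is then linked to the lower outer face by (b), and the corridor along the run is linked to the upper outer face by (a).

Suppose now that the outer faces have the same colour. The run faces have the other colour, and so do the corridors of the stretches that lie in no run. By (a) and (b), each such corridor is linked to the run face on its right and to the run face on its left. If two runs overlap, the closing of the first is opposite the second, so their run faces are linked by (b). All these faces therefore belong to one unbounded region, whose gaps are principal. This settles the case where the origin is in no run. If it is in exactly one run, the inner faces are linked to the ground faces, which are a run face and an outer face.
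\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
By the Borel--Cantelli lemma, the event of Lemma~\ref{lem:principal} almost surely holds for all $m$ from some $m_0$ on. The $u_{m_0}$-picture has a black and a white principal gap within distance $|u_{m_0}|$ of the origin, and both stay principal in all later pictures. Their regions in the limiting picture are unbounded, since a bounded region of the limit is also a region of all sufficiently late pictures. An odd number of sites lie between these two gaps. If all clusters were cycles, one cycle would thus surround exactly one of the two gaps, which is impossible. So there is an infinite path.

For uniqueness, consider a generic $u_m$-picture. Let $I$ be an interval between two consecutive heads, say an upper head on the left and a lower head on the right. Let $W^+$ and $W^-$ be the inner faces above and below $I$. We exhibit a closed curve around $I$ that crosses only two arcs.

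If the outer faces have different colours, start in the upper outer face and go down through the first comb of the left head into $W^-$. Pass under $I$ and cross one arc into the lower outer face. Go up through the first comb of the right head into $W^+$, cross one arc into the upper outer face, and close the curve there.

If they have the same colour, start in $W^+$ and go down through the second comb of the left head into $W^-$. Pass under $I$ and cross two arcs to reach the next lower inner face. Go up through the second comb of the right head into $W^+$, and close the curve there.

With probability tending to $1$ as $m\to\infty$, the $u_m$-picture is generic, it agrees with the limiting picture on $[-3N,3N]$, and $[-\ell,\ell]$ lies in such an interval $I$. The curve can then be drawn in the limiting picture. Every infinite path that meets $[-\ell,\ell]$ crosses it at least twice, so there is at most one such path. Since $\ell\to\infty$, there is almost surely exactly one infinite cluster. Together with Lemma~\ref{lem:ergodic}, this proves the theorem.
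\end{proof}

\begin{thebibliography}{99}

\bibitem{BGP}
J.~Borga, E.~Gwynne and M.~Park, \emph{On the geometry of uniform meandric systems}, Comm. Math. Phys. 404 (2023), 439--494.

\bibitem{CKST}
N.~Curien, G.~Kozma, V.~Sidoravicius and L.~Tournier, \emph{Uniqueness of the infinite noodle}, Ann. Inst. Henri Poincar\'e D 6 (2019), 221--238.

\bibitem{toggles}
D.~Einstein, M.~Farber, E.~Gunawan, M.~Joseph, M.~Macauley, J.~Propp and S.~Rubinstein-Salzedo, \emph{Noncrossing partitions, toggles, and homomesies}, Electron. J. Combin. 23 (2016); arXiv:1510.06362.

\bibitem{FT}
V.~F\'eray and P.~Th\'evenin, \emph{Components in meandric systems and the infinite noodle}, Int. Math. Res. Not. (2023); arXiv:2201.11572.

\bibitem{GHZ}
A.~Glazman, M.~Harel and N.~Zelesko, \emph{Planar percolation and the loop $O(n)$ model}, arXiv:2508.20917.

\bibitem{Grimmett}
G.~Grimmett, \emph{Percolation}, second edition, Springer, 1999.

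\bibitem{HM}
O.~H\"aggstr\"om and P.~Mester, \emph{Some two-dimensional finite energy percolation processes}, Electron. Commun. Probab. 14 (2009), 42--54.

\bibitem{Harris}
T.~E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. 56 (1960), 13--20.

\bibitem{Sheffield}
S.~Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem{Wei}
D.~J. Wei, \emph{Uniform meandric systems as percolation on planar maps: conjectures and a numerical study}, arXiv:2610.03730.

\end{thebibliography}

\end{document}
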